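\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\sph{\mathbb S^d}
\def\va{\varepsilon}
\def\Be{\mathrm B}
\def\vol{\mathrm{vol}}
\def\dist{\mathrm{dist}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Geodesic distance Riesz energy]{Geodesic distance Riesz energy: the critical exponent and the second-order constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the two main results of Bilyk and Dai on Riesz energies defined by the geodesic distance. We find the exact range of exponents for which the uniform distribution is optimal on every projective space, which solves a problem of Bilyk, Matzke, and Nathe. On the sphere, we show that the normalized difference between the optimal discrete and continuous energies converges, and that the geodesic and Euclidean distances give the same limit. This establishes the constant conjectured by Brauchart, Hardin, and Saff for all $-2<s<d$. Whenever a universally optimal lattice exists, the constant is given by its Epstein zeta function.
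\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal values of continuous and discrete Riesz energies when distances are measured along geodesics. Throughout, $\Omega$ is either the sphere $\sph$, $d\ge2$, or one of the projective spaces $\mathbb{RP}^k$, $\mathbb{CP}^k$, $\mathbb{HP}^k$ ($k\ge2$), $\mathbb{OP}^2$. We write $d$ for its real dimension, $\rho$ for the geodesic distance, scaled to have diameter $\pi$, and $\sigma$ for the uniform probability measure.

Put $K_s(r)=r^{-s}/s$ for $s\ne0$ and $K_0(r)=-\log r$. For $s<d$, the energy integral of a Borel probability measure $\mu$ and the optimal $N$-point energy are
\[
I_s(\mu)=\iint K_s(\rho(x,y))\,d\mu(x)\,d\mu(y),\qquad
\mathcal E_s(N)=\inf_{x_1,\dots,x_N}\sum_{i\ne j}K_s(\rho(x_i,x_j)).
\]
Because of the factor $1/s$, one minimizes for every $s$.

Bilyk and Dai \cite{BD}, whose exponent is $\delta=-s$, proved two theorems on the sphere. The first, obtained in part with Matzke \cite{BDM}, shows that $\sigma$ is the only minimizer of $I_s$ for $-1<s<d$, one of many for $s=-1$, and not a minimizer for $s<-1$. The second shows that for $-1<s<d$ the difference $|\mathcal E_s(N)-I_s(\sigma)N^2|$ lies between two positive multiples of $N^{1+s/d}$ (of $N\log N$ if $s=0$). We improve both. Define $s_*$ by
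\[
\begin{array}{c|ccccc}
\Omega&\sph&\mathbb{RP}^k&\mathbb{CP}^k&\mathbb{HP}^k&\mathbb{OP}^2\\ \hline
s_*&-1&(k-3)/2&k-2&2k-3&3
\end{array}
\]
In each case $s_*+1$ is half the dimension of the antipodal set $\{y:\rho(x,y)=\pi\}$.

\begin{thm}\label{T1}
The uniform measure on $\Omega$ behaves as follows:
\begin{enumerate}[(i)]
\item $s_*<s<d$: $\sigma$ is the unique minimizer of $I_s$.
\item $s=s_*$: $\sigma$ is a minimizer, and it is unique unless $\Omega$ is a sphere.
\item $s<s_*$: $\sigma$ is not a minimizer.
\end{enumerate}
\end{thm}

On projective spaces, Bilyk, Matzke, and Nathe \cite{BMN} proved that $\sigma$ is optimal for $s\ge2s_*+1$. They conjectured that there is a single transition value and posed the problem of finding it; see also \cite{BG}. Numerical experiments reported in \cite{BMN} suggested values of at most $-0.59$ for $\mathbb{RP}^2$ and $-0.125$ for $\mathbb{RP}^3$. The true values are $-1/2$ and $0$. They are hard to detect because, in degree $n$, the negative term gains on the positive one only by the factor $n^{s_*-s}$. We do not identify the minimizers for $s<s_*$.

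\begin{thm}\label{T2}
For $d\ge2$ and $-2<s<d$ there are finite constants $e_{s,d}$, given in Definition \ref{d.e}, with the following properties. Let $\Omega=\sph$, and let $|\sph|$ be its area.
\begin{enumerate}[(i)]
\item For $-1<s<d$, as $N\to\infty$,
\begin{align*}
\mathcal E_s(N)&=I_s(\sigma)N^2+e_{s,d}\,|\sph|^{-s/d}N^{1+s/d}+o(N^{1+s/d}),\qquad s\neq0,\\
\mathcal E_0(N)&=I_0(\sigma)N^2-\frac Nd\log\frac N{|\sph|}+e_{0,d}\,N+o(N).
\end{align*}
\item If $\rho(x,y)$ is replaced by $|x-y|$ in $\mathcal E_s$ and $I_s$, the same formulas hold for $-2<s<d$.
\item Let $\Lambda$ be the hexagonal, $E_8$, or Leech lattice of covolume one, for $d=2,8,24$ respectively, and let $\zeta_\Lambda$ be the analytic continuation of $\sum_{x\in\Lambda\setminus\{0\}}|x|^{-s}$. Then $e_{s,d}=\zeta_\Lambda(s)/s$ for $s\ne0$, and $e_{0,d}=\zeta_\Lambda'(0)$.
\end{enumerate}
\end{thm}

Part (iii) uses the universal optimality of these lattices, proved in \cite{CKMRV} for $d=8,24$ and in the recent preprint \cite{OA} for $d=2$. Parts (i) and (ii) do not depend on these works. The range in (i) cannot be enlarged, since $e_{s,d}>0$ for $s<0$, whereas $\mathcal E_s(N)\le I_s(\sigma)N^2$ for $s\le-1$ and even $N$ by \cite[Theorem 1.1]{BD}.

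Parts (ii) and (iii) were conjectured by Brauchart, Hardin, and Saff \cite{BHS}, following Kuijlaars and Saff \cite{KS} for $d=2$. (Their conjecture also covers $d<s<d+2$ and predicts a value for $d=4$; we treat neither.) To our knowledge, the only case known before was the Euclidean logarithmic energy on $\mathbb S^2$, where the limit exists by \cite{BS} and its value follows from \cite{OA}. Otherwise only the order of the second term was known; see \cite{BGHM} for the latest results. In flat geometry, analogous limits were known in $\RR^d$ for $\max(0,d-2)\le s<d$ (see \cite{PS1} and its references) and on tori for $s>-1$ (see \cite{HSSS} and \cite[Theorem 40]{Lew}).

In \S\ref{s.pre} we collect facts about Jacobi expansions. In \S\ref{s.int} we prove Theorem \ref{T1} by weighing the singularity of the kernel at $\rho=0$ against its corner at $\rho=\pi$.

In \S\ref{s.pp} we define $e_{s,d}$ as the least energy of a stationary point process in $\RR^d$, and we show how to round weighted points to true configurations.

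In \S\ref{s.disc} we prove Theorem \ref{T2}. The main difficulty is to cut a finite piece out of a point process without raising its energy per point. This is Lemma \ref{l.cube}, whose proof occupies \S\ref{s.tech}.

\section{Preliminaries}\label{s.pre}

Let $\alpha=\frac d2-1$. Let $\beta=\alpha$ for the sphere and $\beta=\frac12\dim_\RR\mathbb F-1$ for $\mathbb{FP}^k$. Then
\[
\alpha\ge0,\qquad \alpha\ge\beta\ge-\tfrac12,\qquad s_*=\alpha-\beta-1.
\]
We regard kernels as functions $f$ of $z=\cos^2(\rho/2)\in[0,1]$, and write $I_f(\mu)$ for their energy integrals. The following facts are standard; see, e.g., \cite[\S2]{BMN}. The space $L^2(\Omega)$ is the orthogonal sum of the Laplace eigenspaces $\mathcal H_n$, $n\ge0$, whose span is dense in $C(\Omega)$. An integrable kernel $f$ acts on $\mathcal H_n$ as multiplication by
\[
\wh f(n)=\frac1{\Be(\alpha+1,\beta+1)}\int_0^1f(z)R_n(z)z^\beta(1-z)^\alpha dz,\qquad
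R_n(z)=\frac{P_n^{(\alpha,\beta)}(2z-1)}{P_n^{(\alpha,\beta)}(1)},
\]
and $|R_n|\le1$. Suppose that $f^{(j)}(z)=O(z^{-j}(1-z)^{-a-j})$ for some $a<d/2$ and all $j\ge0$. Then Rodrigues' formula and integration by parts give
\begin{equation}\label{e.rod}
\wh f(n)=c_n\int_0^1f^{(n)}(z)z^{n+\beta}(1-z)^{n+\alpha}dz,\qquad
c_n=\frac1{(\alpha+1)_n\Be(\alpha+1,\beta+1)}.
\end{equation}
Put
\[
\phi(z)=\arccos\sqrt z=\rho/2,\qquad F_s=K_s(\phi),\qquad G_s=K_s(\sqrt{1-z}).
\]
Up to an additive constant, $K_s(\rho)=2^{-s}F_s$. For $n\ge1$, \eqref{e.rod} yields $\wh{G_s}(n)=A_n(s)$ and $\wh{\sqrt z}(n)=(-1)^{n-1}J_n$, where
\begin{align*}
A_n(s)&=\tfrac{c_n}2(1+\tfrac s2)_{n-1}\Be(n+\beta+1,\alpha+1-\tfrac s2),\\
J_n&=\tfrac{c_n}2(\tfrac12)_{n-1}\Be(\beta+\tfrac32,n+\alpha+1).
\end{align*}
By Stirling's formula, $J_n\asymp n^{s_*-d}$ and $A_n(s)=O(n^{s-d})$, with $A_n(s)\asymp n^{s-d}$ when $s>-2$. In the same way $\wh{z^b}(n)=O(n^{s_*-d+1-2b})$ for $b>0$.

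The next criterion is known \cite{BMN,BG}; we include a short proof.

\begin{prop}\label{p.crit}
Let $f\in C[0,1]$, or $f=F_s$ with $0\le s<d$. Then $\sigma$ minimizes $I_f$ if and only if $\wh f(n)\ge0$ for all $n\ge1$. If all these coefficients are positive, the minimizer is unique.
\end{prop}

\begin{proof}
Let $\{Y_{n,j}\}$ be a real orthonormal basis of $\mathcal H_n$. Necessity follows from $I_f((1+\va Y_{n,1})\sigma)=I_f(\sigma)+\va^2\wh f(n)$.

Conversely, let $I_f(\mu)<\infty$ and let $\mu_r$ have the bounded density $\mu(B(x,r))/\sigma(B(x,r))$. Averaging over balls multiplies $\mathcal H_n$ by a number $a_n(r)$, which tends to $1$ as $r\to0$. Hence
\[
I_f(\mu_r)=I_f(\sigma)+\sum_{n\ge1}a_n(r)^2\wh f(n)\sum_j\Big(\int Y_{n,j}\,d\mu\Big)^2 .
\]
Also $I_f(\mu_r)=\iint f_r\,d\mu\,d\mu$, where $f_r(x,y)$ is the mean of the kernel over $B(x,r)\times B(y,r)$. For continuous $f$, $f_r\to f$ uniformly. For $f=F_s$, the diagonal is $\mu\times\mu$-null, $f_r\to f$ off it, and $|f_r|\le C(1+|f|)$. This bound is clear if $\rho\ge4r$, and otherwise it follows from $|f_r|\le C(1+|K_s(r)|)$. So $I_f(\mu_r)\to I_f(\mu)$, and Fatou's lemma gives
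$I_f(\mu)\ge I_f(\sigma)+\sum_{n\ge1}\wh f(n)\sum_j(\int Y_{n,j}\,d\mu)^2$. Both claims follow.
\end{proof}

Decay of coefficients is obtained by Darboux's method of subtracting singularities.

\begin{lem}\label{l.decay}
Let $f$ be smooth on $(0,1)$. Suppose that $f=(1-z)^af_1+f_2$ near $1$ and $f=z^bf_3+f_4$ near $0$, where $a>-d/2$, $b>0$, and the $f_i$ are smooth up to the endpoints. Then $\wh f(n)=O(n^{-d-2a}+n^{s_*-d+1-2b})$.
\end{lem}

\begin{proof}
The functions $(1-z)^{a+j}$ and $z^{b+j}$, $j=0,1,\dots$, obey the bound. Given $p$, subtracting a finite combination of them leaves a function in $C^{2p}[0,1]$. Its coefficients are $O(n^{-2p})$, because $|R_n|\le1$ and $R_n$ is an eigenfunction of the symmetric Jacobi differential operator with eigenvalue $-n(n+\alpha+\beta+1)$.
\end{proof}

\section{Geodesic distance Riesz energy integrals}\label{s.int}

Theorem \ref{T1} reduces to the following statement about signs.

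\begin{lem}\label{l.sign}
\begin{enumerate}[\rm(i)]
\item If $\Omega$ is a projective space and $s_*\le s<d$, or a sphere and $-1<s<d$, then $\wh{F_s}(n)>0$ for all $n\ge1$.
\item If $s<s_*$, then $\wh{F_s}(n)<0$ for all large even $n$.
\end{enumerate}
\end{lem}

Its proof needs two comparisons.

\begin{lem}\label{l.ratio}
For $n\ge2$ and $s_*\le s<d$ we have $A_n(s)\ge\frac3{s_*+4}J_n$ and $A_n(-1)\le J_n$.
\end{lem}

\begin{proof}
Put $h=(\alpha-\beta)/2=(s_*+1)/2$ and $\lambda(a)=\Gamma(a+h)/\Gamma(a)$. This function is nondecreasing and log-concave on $(0,\infty)$, so $\lambda(a)/\lambda(a+c)$ is nondecreasing in $a$ for $c>0$. Since $A_n(s)$ increases with $s$,
\begin{align*}
\frac{A_n(s)}{J_n}\ge\frac{A_n(s_*)}{J_n}
&=\frac{\lambda(\beta+\frac32)}{\lambda(\frac12)}\cdot\frac{\lambda(n-\frac12)}{\lambda(n+\beta+1)}\cdot\frac{\lambda(n+2\beta+\frac52+h)}{\lambda(n+\beta+1+h)}\\
&\ge\frac{\lambda(\beta+\frac32)\lambda(\frac32)}{\lambda(\frac12)\lambda(\beta+3)}
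\ge\frac{\lambda(1)\lambda(\frac32)}{\lambda(\frac12)\lambda(\frac52)}
\ge\frac{\lambda(\frac32)}{\lambda(\frac52)}=\frac3{3+2h}.
\end{align*}
The ratio $A_n(-1)/J_n$ is the quotient of the values of the nondecreasing function $\Gamma(a+2h)/\Gamma(a)$ at $\beta+\frac32$ and at $n+\beta+1$, so it is at most $1$.
\end{proof}

\begin{lem}\label{l.even}
Let $2\le s<d$ and $H=K_s(\phi)+K_s(\pi-\phi)$. Then for $n\ge1$
\[
\wh H(n)\ge2(s+1)(2/\pi)^{s+2}A_n(s).
\]
\end{lem}

\begin{proof}
Let $\psi=\frac\pi2-\phi=\arcsin\sqrt z$. By the gamma integral and \cite[5.13.2]{DLMF},
\begin{align*}
sH&=\int_0^\infty\cosh(y\psi)\,p_1(y)\,dy,& p_1(y)&=\frac{2y^{s-1}e^{-\pi y/2}}{\Gamma(s)},\\
sG_s=\cos^{-s}\psi&=\int_0^\infty\cosh(y\psi)\,p_2(y)\,dy,& p_2(y)&=\frac{2^{s-1}}{\pi\Gamma(s)}\Big|\Gamma\Big(\frac{s+iy}2\Big)\Big|^2 .
\end{align*}
We claim that $p_1/p_2$ increases. The product formula for $\Gamma$ gives
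\[
\frac{d}{dy}\log\frac{p_1}{p_2}=\frac{s-1}y-\frac\pi2+\sum_{j\ge0}\frac{2y}{t_j^2+y^2},\qquad t_j=s+2j.
\]
At $s=2$ this equals $\frac\pi2(\coth\frac{\pi y}2-1)>0$. Its derivative in $s$ is $\frac1y-y\sum_j4t_j(t_j^2+y^2)^{-2}$. This is nonnegative for $s\ge2$, by the telescoping bound
\[
\frac{4t}{(t^2+y^2)^2}\le\frac1{t(t-2)+y^2}-\frac1{t(t+2)+y^2},\qquad t\ge2,
\]
as in Makai's proof of Mathieu's inequality. The claim follows.

We have the classical expansion $\cosh(y\psi)=1+y^2\sum_{k\ge1}u_k(y)z^k$, where $u_k(y)=\frac1{(2k)!}\prod_{j=1}^{k-1}(y^2+4j^2)$ is nondecreasing. Chebyshev's integral inequality for the measure $y^2p_2\,dy$ gives
\[
\frac{\int u_ky^2p_1\,dy}{\int u_ky^2p_2\,dy}\ge\frac{\int y^2p_1\,dy}{\int y^2p_2\,dy}=\frac{2s(s+1)(2/\pi)^{s+2}}{s},
\]
the last two integrals being second derivatives in $\psi$ at $0$. Thus $H-2(s+1)(2/\pi)^{s+2}G_s$ has nonnegative Maclaurin coefficients in degrees $k\ge1$. Now apply \eqref{e.rod}.
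\end{proof}

\begin{proof}[Proof of Lemma \ref{l.sign}]
(i) For the sphere this is \cite[Lemma 3.2]{BD}, so let $\Omega$ be projective. The case $n=1$ follows from \eqref{e.rod} and $F_s'>0$. Let $n\ge2$.

Suppose that $f$ is holomorphic in $U=\mathbb C\setminus((-\infty,0]\cup[1,\infty))$, real on $(0,1)$, and continuous up to each side of the slits except at $1$. Suppose also that $|f|\le C(|1-z|^a+|1-z|^{-a})$ with $0<a<1$. Cauchy's formula gives
$f^{(n)}(z)=\frac{n!}\pi\int_{\RR\setminus[0,1]}\im f(\xi+i0)(\xi-z)^{-n-1}d\xi$. Inserting this in \eqref{e.rod}, we get
\begin{equation}\label{e.cauchy}
\wh f(n)=\int_0^\infty\im f(1+v+i0)\,q_+(v)\,dv+(-1)^{n-1}\int_0^\infty\im f(-v+i0)\,q_-(v)\,dv,
\end{equation}
with the positive weights
\[
q_+(v)=\frac{c_nn!}\pi\int_0^1\frac{z^{n+\beta}(1-z)^{n+\alpha}}{(v+1-z)^{n+1}}dz,\qquad
q_-(v)=\frac{c_nn!}\pi\int_0^1\frac{z^{n+\beta}(1-z)^{n+\alpha}}{(v+z)^{n+1}}dz.
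\]
For $|s|<2$ put $\kappa_s=\sin(\pi s/2)/s>0$, with $\kappa_0=\pi/2$. Taking $f=G_s$ and $f=\sqrt z$ gives
\begin{equation}\label{e.mom}
\kappa_s\int_0^\infty v^{-s/2}q_+\,dv=A_n(s),\qquad\int_0^\infty\sqrt v\,q_-\,dv=J_n .
\end{equation}
The function $\phi$ maps $U$ onto the strip $0<\operatorname{Re}\phi<\pi/2$. If $v=\sinh^2u$, $u>0$, then $\phi(1+v+i0)=-iu$ and $\phi(-v+i0)=\frac\pi2-iu$. Since $|K_s'(w)|=|w|^{-s-1}$ and $s>-1$,
\begin{equation}\label{e.im}
|\im K_s(a\pm iu)|\le a^{-s-1}u\le a^{-s-1}\sqrt v,\qquad a>0.
\end{equation}
Consequently, for $s<2$,
\begin{equation}\label{e.low}
\wh{F_s}(n)\ge\kappa_s\int_0^\infty u^{-s}q_+\,dv-(2/\pi)^{s+1}J_n.
\end{equation}

\emph{Case $0\le s<2$.} Here $u^{-s}\ge v^{-s/2}$, so \eqref{e.mom} and Lemma \ref{l.ratio} give
$\wh{F_s}(n)\ge\big(\frac3{s+4}-(2/\pi)^{s+1}\big)J_n$. This is positive, because $\log\frac\pi2>\frac13$ implies $(\pi/2)^{s+1}>1+\frac{s+1}3$.

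\emph{Case $s<0$.} Then $\Omega=\mathbb{RP}^2$, $\alpha=0$, $\beta=-\frac12$, and $a=-s/2\in(0,\frac14]$. Consecutive coefficients of $\sinh^2u$, as a series in $u^2$, have ratio at most $1/3$. Hence $v(1-u^2/3)\le u^2$, that is, $u^2\ge v/(1+v/3)$. It follows that $u^{-s}\ge v^a(1+v/3)^{-1/4}$. For $-1<p<n$ we have
\[
\int_0^\infty v^pq_+\,dv=\frac{c_nn!}\pi\Be(p+1,n-p)\,\Be(n+\tfrac12,p+1).
\]
So the probability density proportional to $v^aq_+$ has mean
$\frac{a+1}{n-a-1}\cdot\frac{a+1}{n+a+3/2}\le\frac59$. By Jensen's inequality, the first term in \eqref{e.low} is at least $(27/32)^{1/4}A_n(s)$. Therefore
\[
\wh{F_s}(n)\ge\Big(\tfrac67(27/32)^{1/4}-(2/\pi)^{1/2}\Big)J_n>(0.82-0.80)J_n>0.
\]

\emph{Case $s\ge2$.} Formula \eqref{e.cauchy} applies to the bounded function $f=K_s(\pi-\phi)$. By \eqref{e.mom}, \eqref{e.im}, and Lemma \ref{l.ratio},
\[
|\wh f(n)|\le\pi^{-s-1}A_n(-1)+(2/\pi)^{s+1}J_n\le\tfrac98(2/\pi)^{s+1}J_n.
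\]
Since $F_s=H-f$, Lemmas \ref{l.ratio} and \ref{l.even} give
\[
(\pi/2)^{s+1}\wh{F_s}(n)\ge\Big(\frac{12(s+1)}{\pi(s+4)}-\frac98\Big)J_n\ge\Big(\frac6\pi-\frac98\Big)J_n>0 .
\]

(ii) The function $\phi/\sqrt{1-z}$ is analytic at $z=1$, with value $1$. Near $z=0$, $F_s$ is an analytic function of $\sqrt z$ with linear coefficient $(2/\pi)^{s+1}$. So Lemma \ref{l.decay} applies to $F_s-G_s-(2/\pi)^{s+1}\sqrt z$ with $a=1-s/2$ and $b=3/2$, and gives
\[
\wh{F_s}(n)=(-1)^{n-1}(2/\pi)^{s+1}J_n+O(n^{s-d}+n^{s_*-d-2}).
\]
For $s<s_*$ the first term dominates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
On the sphere with $s=-1$, all centrally symmetric measures are minimizers \cite[Theorem 1.1]{BD}. Every other case follows from Lemma \ref{l.sign} and Proposition \ref{p.crit}.
\end{proof}

\section{Point processes and rounding}\label{s.pp}

From now on $-2<s<d$. Let $g_t(x)=e^{-t|x|^2}$, and let $b_s(t)$ equal $0$, $e^{-t}$, or $1$ according as $s>0$, $s=0$, or $s<0$. Then
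\begin{equation}\label{e.gauss}
K_s(r)=\int_0^\infty\big(e^{-tr^2}-b_s(t)\big)\,dm_s(t),\qquad dm_s(t)=\frac{t^{s/2-1}\,dt}{2\Gamma(1+s/2)},
\end{equation}
and for each $r$ the integrand has constant sign.

Call a point process $\eta=\sum_i\delta_{x_i}$ in $\RR^d$, with repeated points allowed, \emph{admissible} if it is stationary, has intensity one, and satisfies $\EE\,\eta(B)^2<\infty$ for bounded $B$. We refer to \cite{DV} for background. The pair measure $\gamma$ of $\eta$ is defined by
$\EE\sum_{i\ne j}f(x_i,x_j)=\iint f(x,x+u)\,dx\,d\gamma(u)$. By the Cauchy--Schwarz inequality it is uniformly bounded on unit balls. The covariance $\delta_0+\gamma-du$ is positive definite, so the Bochner--Schwartz theorem provides a tempered measure $S\ge0$ such that
\begin{equation}\label{e.spec}
\int f\,d(\delta_0+\gamma-du)=\int\wh f\,dS,\qquad\EE\Big|\int f\,d(\eta-dx)\Big|^2=\int|\wh f|^2dS
\end{equation}
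for Schwartz functions $f$. On $\RR^d$ we use the notation $\wh f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Set
\[
v_\eta(t)=1+\int g_t\,d\gamma-(\pi/t)^{d/2}=\int\wh{g_t}\,dS,\qquad v_*(t)=\max\{0,1-(\pi/t)^{d/2}\}.
\]
Clearly $v_\eta\ge v_*$, and $v_*-1+b_s$ is $m_s$-integrable.

\begin{defn}\label{d.e}
The energy of an admissible process, and the least such energy, are
\[
W_s(\eta)=\int_0^\infty(v_\eta-1+b_s)\,dm_s\in(-\infty,\infty],\qquad e_{s,d}=\inf_\eta W_s(\eta).
\]
\end{defn}

Related energies defined through pair correlations appear in \cite{Leb}. We have $e_{s,d}\ge\int(v_*-1+b_s)\,dm_s>-\infty$, and this bound is positive for $s<0$.

Let $k(\xi)=\int_0^1\wh{g_t}(\xi)\,dm_s(t)$. Since $\wh{g_t}(\xi)=(\pi/t)^{d/2}e^{-|\xi|^2/4t}$, the function $k$ is continuous away from $0$, decays rapidly, and is comparable to $|\xi|^{s-d}$ for $|\xi|\le1$. If $W_s(\eta)<\infty$, then $\int(v_\eta-v_*)\,dm_s<\infty$, and so
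\begin{equation}\label{e.fin}
\int k\,dS=\int_0^1v_\eta\,dm_s<\infty,\qquad\int_1^\infty\!\!\int g_t\,d\gamma\,dm_s(t)<\infty .
\end{equation}
In particular $S(\{0\})=0$. Hence for every Schwartz function $\chi$, as $R\to\infty$,
\begin{equation}\label{e.lln}
\EE\Big|R^{-d}\int\chi(x/R)\,d(\eta-dx)\Big|^2=\int|\wh\chi(R\xi)|^2dS(\xi)\to0 .
\end{equation}

We use universal optimality in the following form (\cite[Theorem 1.4]{CKMRV} and the main theorem of \cite{OA}). Let $\Lambda$ be one of the lattices in Theorem \ref{T2}(iii), and let $B_r$ be the centered ball of radius $r$. If $P\subset\RR^d$ is a locally finite set with $\#(P\cap B_r)/|B_r|\to1$, then for every $t>0$
\begin{equation}\label{e.uo}
\liminf_{r\to\infty}\frac1{|B_r|}\sum_{x\ne y\in P\cap B_r}g_t(x-y)\ge\sum_{x\in\Lambda\setminus\{0\}}g_t(x).
\end{equation}
The idea of passing from such bounds to long-range energies is taken from \cite{PS2}.

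\begin{prop}\label{p.lat}
Let $\eta_\Lambda$ be a uniformly translated lattice $\Lambda$ of covolume one. Then $W_s(\eta_\Lambda)=\zeta_\Lambda(s)/s$ for $s\ne0$, and $W_0(\eta_\Lambda)=\zeta_\Lambda'(0)$. In particular $e_{s,d}<\infty$. If \eqref{e.uo} holds, then $e_{s,d}=W_s(\eta_\Lambda)$.
\end{prop}

\begin{proof}
Here $v=v_{\eta_\Lambda}=\sum_{x\in\Lambda}g_t(x)-(\pi/t)^{d/2}$, which is exponentially small as $t\to0$. The usual theta-function continuation reads $\zeta_\Lambda(s)/s=\int(v-1)\,dm_s$ for $0<s<d$. Thus
\[
\frac{\zeta_\Lambda(s)+1}s=\int_0^\infty(v-1+e^{-t})\,dm_s,
\]
and this persists for $-2<s<d$ by analyticity. Together with \eqref{e.gauss} at $r=1$, it gives the stated values.

Now let $W_s(\eta)<\infty$. By Wiener's ergodic theorem, $\eta(B_r)/|B_r|$ converges almost surely to the intensity conditioned on the invariant $\sigma$-field, which equals $1$ by \eqref{e.lln}. Displace the points independently and uniformly in balls of radius $\va$. They become distinct and keep density one, and $\gamma$ is convolved with an approximate identity. Take expectations in \eqref{e.uo}, use Fatou's lemma, and let $\va\to0$. This gives $v_\eta\ge v$ for all $t$, so $W_s(\eta)\ge W_s(\eta_\Lambda)$.
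\end{proof}

Next let $Y$ be a cube in $\RR^d$, or a $d$-sphere of any radius with either distance, and let $V$ be its volume. For $\nu=\sum_iw_i\delta_{x_i}+h\,d\vol$, with finitely many labelled atoms and bounded real $h$, define
\[
D(\nu)=\iint K_s(\dist(x,y))\,d\nu(x)\,d\nu(y),
\]
\emph{omitting the interaction of each atom with itself}. Put $q=-s$ if $s<0$, and $q=1$ otherwise. Then $0<q<d$ and $-K_s(r)\le Cr^q$.

\begin{lem}\label{l.round}
Let $\nu$ as above have $0<w_i\le1$, $h\ge0$, integer mass $M$, and $D(\nu)<\infty$. Put $\ell(\nu)=\#\{i:w_i<1\}+\int h\,d\vol$. Then there is a random sum $\mu$ of $M$ unit point masses such that $\EE\mu=\nu$ and
\[
\EE D(\mu)\le D(\nu)+C_{s,d}\,V\,(\ell(\nu)/V)^{1-q/d}.
\]
\end{lem}

\begin{proof}
We may assume that $\ell=\ell(\nu)>0$; then $\ell\ge1$, since $M$ is an integer. For each real $n\ge1$, $Y$ has a partition into at most $n$ Borel cells of diameter at most $C(V/n)^{1/d}$.

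Take $n=\ell$. In each cell $P$ with $h_P=\int_Ph>0$, replace $h$ by $n_P=\lceil h_P\rceil$ independent points with density $h/h_P$, each of weight $h_P/n_P$. This preserves the mean measure. As $\sum n_P\le2\ell$, the expected change of $D$ is
\[
-\sum_P\frac1{n_P}\iint_{P\times P}K_s(\dist(x,y))\,h(x)h(y)\le C\ell\,(V/\ell)^{q/d}.
\]
At most $3\ell$ atoms now have weight in $(0,1)$.

The remaining step is pivotal, or pipage, rounding \cite{DT,AS}. If $n\ge2$ such atoms remain, two of them, $x_i$ and $x_j$, lie within $C(V/n)^{1/d}$ of each other. Replace their weights by $w_i+\xi$ and $w_j-\xi$, where $\xi$ has mean zero and takes the two values $\min(1-w_i,w_j)$ and $-\min(w_i,1-w_j)$. At least one weight becomes $0$ or $1$. The mean measure is preserved, and the expected change of $D$ is
\[
-2K_s(\dist(x_i,x_j))\,\EE\xi^2\le C(V/n)^{q/d}.
\]
A single fractional atom cannot remain, because the mass is an integer. The total cost is at most $C\sum_{n\le3\ell}(V/n)^{q/d}\le C\ell\,(V/\ell)^{q/d}$.
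\end{proof}

\section{Discrete Riesz energy}\label{s.disc}

Part (iii) of Theorem \ref{T2} is contained in Proposition \ref{p.lat}. To treat the other parts, let $L=(N/|\sph|)^{1/d}$, so that the sphere $Y=L\sph$ has area $N$. For $Z=(x_1,\dots,x_N)$ in $\sph$, and either distance on $Y$, put
\[
\mathcal W_N(Z)=\frac1N\Big(D\Big(\sum_i\delta_{Lx_i}\Big)-D(\vol)\Big).
\]
If $E$ and $I$ denote the energies of $Z$ and of $\sigma$ on the unit sphere, then
\begin{equation}\label{e.scale}
\mathcal W_N=\frac{E-N^2I}{NL^s}\quad(s\ne0),\qquad\mathcal W_N=\frac{E-N^2I}N+\log L\quad(s=0).
\end{equation}
So parts (i) and (ii) amount to the following.

\begin{thm}\label{T3}
As $N\to\infty$, $\inf_Z\mathcal W_N(Z)\to e_{s,d}$, for the geodesic distance if $-1<s<d$, and for the Euclidean distance if $-2<s<d$.
\end{thm}

\begin{rem}
By Stolarsky's principle \cite{St}, the squared spherical cap $L^2$ discrepancy is a constant multiple of $N^{-2}E-I$ for the Euclidean distance and $s=-1$. Hence the optimal discrepancy, multiplied by $N^{\frac12+\frac1{2d}}$, has a positive limit, as conjectured in \cite{Br}.
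\end{rem}

The upper estimate rests on the next lemma, which is proved in \S\ref{s.tech}.

\begin{lem}\label{l.cube}
For each $\va>0$ there are an integer $R$ and a random configuration $\mu$ of exactly $R^d$ points in $Q=[0,R]^d$ such that
\[
\EE\mu=1_Q\,dx,\qquad\EE D(\mu)\le D(1_Q\,dx)+(e_{s,d}+\va)R^d .
\]
\end{lem}

In physical terms, the uniform electron gas has no more energy than jellium. Statements of this kind for $s\ge d-2$ are due to Cotar and Petrache \cite{CP} and to Lewin, Lieb, and Seiringer \cite{LLS}. From \cite{LLS} we borrow the idea of a compensating layer of fluid, which we combine with a smooth cutoff and Lemma \ref{l.round}.

\subsection{Proof of Theorem \ref{T3}: upper estimate}
Let $\Phi$ be the equal-area azimuthal map from a centered ball in $\RR^d$ onto $\sph$ minus a point. It is smooth, and its differential at $0$ is an isometry. Fix $\va$, $R$, $\mu$ as in Lemma \ref{l.cube}, and let $\va'>0$ be small. By Vitali's theorem, finitely many disjoint caps cover all but $\va'$ of the measure $\sigma$, each so small that the rotated copy of $\Phi$ centered there distorts distances by a factor in $[1-\va',1+\va']$.

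Dilate by $L$ and pack the parameter balls with translates of $Q$. For large $N$, the images of these cubes cover all of $Y$ except for a set $Y_0$ of integer area at most $2\va'N$. Place independent copies of $\mu$ in the cubes. Independently, apply Lemma \ref{l.round} to $1_{Y_0}d\vol$. We obtain $N$ random points.

Each piece has the area measure as its mean. By independence, the expected interactions between different pieces cancel the corresponding terms of $D(\vol)$ exactly. Inside a cube, the distortion changes $K_s$ by at most $C\va'(1+|K_s|)$. The expected sum of $|K_s|$ over pairs of points of $\mu$ is finite, since $K_s$ is bounded below on bounded sets. Hence
\[
\EE\,\mathcal W_N\le e_{s,d}+\va+C'\va'+C(\va')^{1-q/d},
\]
with $C'$ independent of $N$ and $\va'$. Let $N\to\infty$, then $\va'\to0$, then $\va\to0$.

\subsection{Proof of Theorem \ref{T3}: lower estimate}
We first split off a positive definite part of the kernel. Write $r=|x-y|=2\sqrt{1-z}$. By \eqref{e.rod}, $e^{-tr^2}$ has positive coefficients.

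\begin{lem}\label{l.split}
Under the hypotheses of Theorem \ref{T3}, on the unit sphere,
\[
K_s(\dist(x,y))=\int_0^\infty e^{-tr^2}\omega(t)\,dm_s(t)+H(z).
\]
Here $H\in C[0,1]$ and $\wh H(n)\ge0$ for $n\ge1$, while $0\le\omega\le2$, $\omega$ vanishes near $0$, and $\omega(t)=1+O(t^{-c})$ as $t\to\infty$ for some $c>0$.
\end{lem}

\begin{proof}
For $p>-2$ and $T>0$, \eqref{e.gauss} gives
\begin{equation}\label{e.entire}
K_p(r)-\int_T^\infty e^{-tr^2}dm_p=\text{const}+\int_0^T(e^{-tr^2}-1)\,dm_p,
\end{equation}
an entire function of $z$. This settles the Euclidean case, with $\omega=1_{[1,\infty)}$.

In the geodesic case $\rho=2\arcsin(r/2)$, so $K_s(\rho)=K_s(r)+\sum_{j\ge1}a_jr^{2j-s}$ near $r=0$. The function
\[
f=K_s(\rho)-K_s(r)-\sum_{1\le j<s/2}a_jr^{2j-s}
\]
is continuous and satisfies Lemma \ref{l.decay} with $b=\frac12$ and some $a>\max(0,-s/2)$. Choose $p$ with $\max(-2a,-1)<p<\min(s,0)$; this is where $s>-1$ is needed. Then $\wh f(n)=o(n^{p-d})$, so the coefficients of $f+K_p(r)$ exceed a positive multiple of $n^{p-d}$ for large $n$.

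Define $\omega_0$ by $\omega_0\,dm_s=dm_s+\sum_{1\le j<s/2}a_j(s-2j)\,dm_{s-2j}-dm_p$. Then $\omega_0-1$ is a finite combination of negative powers of $t$. Fix $T_0$ with $0\le\omega_0\le2$ on $[T_0,\infty)$, and for $T\ge T_0$ put
\[
H_T=K_s(\rho)-\int_T^\infty e^{-tr^2}\omega_0\,dm_s .
\]
By \eqref{e.entire}, $H_T$ differs from $f+K_p(r)$ by an entire function. So $H_T$ is continuous, and $\wh{H_{T_0}}(n)>0$ for all but finitely many $n$. As $T\to\infty$, $\wh{H_T}(n)$ increases to $2^{-s}\wh{F_s}(n)$ for each $n\ge1$, and this limit is positive by Lemma \ref{l.sign}. Take $H=H_T$ and $\omega=\omega_01_{[T,\infty)}$ with $T$ large.
\end{proof}

Consider configurations $Z_N$ along any sequence $N\to\infty$ on which $\mathcal W_N=\mathcal W_N(Z_N)$ is bounded above. It suffices to show that $\liminf\mathcal W_N\ge e_{s,d}$ along some subsequence. Put
\[
u_N(t)=\frac1N\sum_{i,j}g_t(Lx_i-Lx_j),\qquad v_N(t)=u_N(t)-\int_Yg_t(x-y)\,d\vol(y),\quad x\in Y.
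\]
The last integral equals $|\mathbb S^{d-1}|\int_0^{2L}e^{-tr^2}r^{d-1}(1-\frac{r^2}{4L^2})^{d/2-1}dr$. It is at most $(\pi/t)^{d/2}$ and tends to this value. Since $u_N\ge1$, and $v_N\ge0$ by Proposition \ref{p.crit}, we get $v_N\ge v_*$.

Write $\omega_L(t)=\omega(L^2t)$. Lemma \ref{l.split}, together with Proposition \ref{p.crit} for $H$, gives
\[
\frac{E-N^2I}{NL^s}\ge\int_0^\infty\omega_L(v_N-1)\,dm_s-L^{-s}H(1).
\]
If $s>0$, the last term tends to zero. If $s\le0$, then $K_s(\dist)-K_s(r)\to0$ as $r\to0$, and comparison with \eqref{e.gauss} shows that $-H(1)=\int(\omega-1+b_s)\,dm_s$. Substitute $L^2t$ for $t$ in this integral, and use \eqref{e.scale} and $\int(e^{-L^2t}-e^{-t})\,dm_0=-\log L$. This gives $\mathcal W_N\ge\int(\omega_Lv_N-1+b_s)\,dm_s$ for $s\le0$. In all cases, dominated convergence and the properties of $\omega$ yield
\begin{equation}\label{e.lb}
\mathcal W_N\ge\int_0^\infty\omega_L(v_N-v_*)\,dm_s+\int_0^\infty(v_*-1+b_s)\,dm_s+o(1).
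\end{equation}
In particular $\min_{[1,2]}v_N$ is bounded. As $u_N$ is nonincreasing, $u_N(2)$ is bounded.

Let $\Phi_L(x)=L\Phi(x/L)$, and let $\eta_N$ be the preimage under $\Phi_L$ of a uniformly rotated copy of $LZ_N$. The process $\eta_N$ has intensity one on a ball of volume $N$. For $\varphi\in C_c(\RR^d)$ with $\varphi\ge0$ and $\int\varphi=1$, and for large $N$,
\begin{equation}\label{e.palm}
\EE\iint\varphi(x)\,g_t(\Phi_L(x)-\Phi_L(y))\,d\eta_N(x)\,d\eta_N(y)=u_N(t).
\end{equation}
Moreover $|\Phi_L(x)-\Phi_L(y)|\to|x-y|$ locally uniformly. Taking $t=2$, we see that $\EE\,\eta_N(B)^2$ is bounded for each bounded $B$. So a subsequence converges in law, in the vague topology, to a point process $\eta$. It has locally finite second moments and, by uniform integrability, intensity one.

Every translation of $\RR^d$ is a locally uniform limit of maps $\Phi_L^{-1}O_L\Phi_L$, where $O_L$ is a rotation through an angle $O(1/L)$. These maps preserve the law of $\eta_N$. Hence $\eta$ is stationary, and so admissible.

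In \eqref{e.palm}, insert a continuous compactly supported cutoff in $y$, pass to the limit, and remove the cutoff. This gives $v_\eta(t)\le\liminf v_N(t)$ for each $t$. By \eqref{e.lb} and Fatou's lemma, $\liminf\mathcal W_N\ge W_s(\eta)\ge e_{s,d}$. \qed

\section{Proof of Lemma \ref{l.cube}}\label{s.tech}

Fix an admissible $\eta=\sum\delta_{x_i}$ with $W_s(\eta)<\infty$, and fix $\va\in(0,1)$. Choose $\chi,\theta\in C_c^\infty((0,1)^d)$ with disjoint supports such that $0\le\chi\le1$, $|\{\chi=1\}|\ge1-\va$, $\theta\ge0$, and $\int\theta=1$. For an integer $R\to\infty$, put $\chi_R=\chi(\cdot/R)$, $\theta_R=\theta(\cdot/R)$, and
\[
X=R^{-d}\int\chi_R\,d(\eta-dx),\qquad\tau=\chi_R\,(\eta-dx)-X\theta_R\,dx .
\]
The signed measure $\tau$ has total mass zero. Its atoms have weights $w_i=\chi_R(x_i)$, and
\begin{equation}\label{e.X}
\sum w_i\le R^d(1+|X|),\qquad\EE\sum w_i^2=R^d\|\chi\|_2^2,\qquad\EE X^2\to0,
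\end{equation}
the last by \eqref{e.lln}. Let $\|\tau\|_t^2=\iint g_t(x-y)\,d\tau\,d\tau=(2\pi)^{-d}\int\wh{g_t}\,|\wh\tau|^2$, with the diagonal included. Since $\tau$ has mass zero, \eqref{e.gauss} gives
\begin{equation}\label{e.D}
D(\tau)=\int_0^\infty\Big(\|\tau\|_t^2-(1-b_s(t))\sum w_i^2\Big)dm_s(t).
\end{equation}
Note that $\int_0^1(1-b_s)\,dm_s$ and $\int_1^\infty(b_s+t^{-d/2})\,dm_s$ are finite.

\subsection{Energy of the cutoff}
We show that
\begin{equation}\label{e.cut}
R^{-d}\,\EE D(\tau)\to\|\chi\|_2^2\,W_s(\eta).
\end{equation}

Let $t\ge1$ first. By \eqref{e.X}, the terms of $\|\tau\|_t^2$ that involve $X\theta_R$ are bounded in absolute value by $Ct^{-d/2}R^d|X|(1+|X|)$. They contribute $o(R^d)$ to $\EE D(\tau)$. With $a(u)=\int\chi(x)\chi(x+u)\,dx$, the other terms give
\[
R^{-d}\,\EE\Big(\|\chi_R(\eta-dx)\|_t^2-\sum w_i^2\Big)=\int g_t(u)\,a(u/R)\,d(\gamma-du).
\]
This tends to $\|\chi\|_2^2(v_\eta(t)-1)$, and by \eqref{e.fin} the convergence is dominated on $[1,\infty)$. To prove \eqref{e.cut}, it remains to check that
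\begin{equation}\label{e.small}
R^{-d}\int_0^1\EE\|\tau\|_t^2\,dm_s\to\|\chi\|_2^2\int k\,dS .
\end{equation}

We have $\wh\tau(\zeta/R)=\int\chi_R(x)\big(e^{-i\zeta\cdot x/R}-\wh\theta(\zeta)\big)\,d(\eta-dx)$. By \eqref{e.spec}, the left side of \eqref{e.small} equals $\int k_R\,dS$, where
\[
k_R(\xi)=(2\pi)^{-d}\int k(\zeta/R)\,|\Psi(\zeta,R\xi)|^2d\zeta,\qquad\Psi(\zeta,y)=\wh\chi(\zeta+y)-\wh\theta(\zeta)\wh\chi(y).
\]
Choose $M>0$ with $\int(1+|\xi|)^{-M}dS<\infty$, and let $\kappa(\xi)=|\xi|^{s-d}(1+|\xi|)^{-M}$. Then $k\le C\kappa$, and $\int\kappa\,dS<\infty$ by \eqref{e.fin}. Fix $\xi\ne0$, put $y=R\xi$, and split the integral defining $k_R(\xi)$ in two.

On $|\zeta|\ge|y|/2$ we have $k(\zeta/R)\le C\kappa(\xi)$, so this part is at most $C\kappa(\xi)$. Since $\wh\chi(y)\to0$, the substitution $\zeta=\zeta'-y$ and Plancherel's theorem show that it tends to $\|\chi\|_2^2\,k(\xi)$.

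On $|\zeta|<|y|/2$ we use $\Psi(0,y)=0$. By the mean value theorem, $|\Psi(\zeta,y)|\le C_j|\zeta|(1+|y|)^{-j}$ for every $j$. Also
\[
k(\zeta/R)\le C\kappa(\xi)\,(|y|/|\zeta|)^{d-s}(1+|y|)^M.
\]
Because $s>-2$, the function $|\zeta|^{s-d+2}$ is locally integrable. So this part is at most $C_j\kappa(\xi)|y|^{d+2}(1+|y|)^{M-2j}\le C\kappa(\xi)/(1+|y|)$ for large $j$.

Thus $k_R\le C\kappa$ and $k_R\to\|\chi\|_2^2\,k$ away from the $S$-null set $\{0\}$. Dominated convergence proves \eqref{e.small}, and hence \eqref{e.cut}.

\subsection{Positivity and rounding}
The measure $1_Q\,dx+\tau$ is nonnegative outside the event $A=\{X\|\theta\|_\infty>1\}$, and $\mathbb P(A)\to0$. We now remove this event without changing the mean.

The density of the diffuse part of $\tau$ is bounded by $C(1+|X|)$. In \eqref{e.D}, discard $\|\tau\|_t^2$ for $t\le1$. For $t\ge1$, keep only the cross terms between the atoms and the diffuse part, the rest being nonnegative. With \eqref{e.X}, this gives $D(\tau)\ge-CR^d(1+|X|)^2$. Hence
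\begin{equation}\label{e.bad}
\EE[1_{A^c}D(\tau)]\le\EE D(\tau)+o(R^d).
\end{equation}

Since $0\le\EE[1_A\eta]\le dx$ and $X>0$ on $A$, we have $\EE[1_A\tau]=f\,dx$, where $f$ is supported in $Q$ and
\[
\int f=0,\qquad-\va_R\le f\le1,\qquad\va_R:=\mathbb P(A)+\|\theta\|_\infty\EE|X|\to0.
\]
So $\int f^2\le\int|f|\le2\va_RR^d$ for large $R$. For $t\le1$ use $\|f\,dx\|_t^2\le\mathbb P(A)\,\EE\|\tau\|_t^2$, and for $t\ge1$ use $\|f\,dx\|_t^2\le(\pi/t)^{d/2}\int f^2$. With \eqref{e.small}, these give
\begin{equation}\label{e.f}
D(f\,dx)=\int_0^\infty\|f\,dx\|_t^2\,dm_s=o(R^d).
\end{equation}

Using an independent coin, define
\[
\nu=1_Q\,dx+\begin{cases}1_{A^c}\,\tau&\text{with probability }1-\va,\\[2pt] \frac{1-\va}{\va}\,f\,dx&\text{with probability }\va.\end{cases}
\]
Then $\nu$ has mass $R^d$, and $\EE\nu=1_Q\,dx$ because $\EE\tau=0$. Once $\va_R\le\va$, its diffuse part is nonnegative. By \eqref{e.cut}, \eqref{e.bad}, and \eqref{e.f},
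\[
\EE D(\nu)-D(1_Q\,dx)=\EE D(\nu-1_Q\,dx)\le\big((1-\va)\|\chi\|_2^2\,W_s(\eta)+o(1)\big)R^d .
\]

The fractional atoms of $\nu$ lie in $\{0<\chi_R<1\}$, so their expected number is at most $\va R^d$. The diffuse mass is at most $R^d(\va+|X|)$, except on an event of probability at most $\va+\mathbb P(A)$, where it equals $R^d$. Hence $\EE\,\ell(\nu)\le4\va R^d$ for large $R$.

Apply Lemma \ref{l.round} conditionally on $\nu$, and use Jensen's inequality. We obtain a random configuration $\mu$ of $R^d$ points with $\EE\mu=1_Q\,dx$ and
\[
R^{-d}\big(\EE D(\mu)-D(1_Q\,dx)\big)\le(1-\va)\|\chi\|_2^2\,W_s(\eta)+C_{s,d}(4\va)^{1-q/d}+o(1).
\]
Since $1-\va\le\|\chi\|_2^2\le1$, the lemma follows by choosing $W_s(\eta)$ close to $e_{s,d}$, then $\va$ small, and then $R$ large. \qed

\end{document}
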